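\documentclass[12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\title{Branched coverings of spheres by topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Alexander's branched covering theorem to manifolds which need not be triangulable. This answers a question of Heinonen and Semmes. More precisely, we show that
\begin{itemize}
\item[(1)] every oriented, closed topological $n$-manifold admits an open, finite-to-one map onto the $n$-sphere;
\item[(2)] for connected manifolds of dimension $n\geq5$, the degree of this map can be any integer above a bound which depends only on $n$.
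\end{itemize}
The construction introduces infinitely many handles, which are then removed by cutting and pasting branched double coverings of pillowcase type.
\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

One of the oldest ways to describe a manifold is to spread it over a sphere. In 1920, Alexander~\cite{Al} proved that this is possible for every oriented, closed, triangulated manifold. He colours the vertices of a barycentric subdivision and sends each top-dimensional simplex to one of two hemispheres. The conclusion of the theorem makes sense for all topological manifolds, but the proof depends entirely on the triangulation.

In the topological category, a \emph{branched covering} is a continuous, open map with discrete fibers. By the theorem of \v{C}ernavski\u{\i} and V\"ais\"al\"a~\cite{Ce,Va}, such a map between connected, closed $n$-manifolds is an ordinary finite covering over the complement of a closed set of dimension at most $n-2$, the branch locus. We call it $d$-fold if this covering has $d$ sheets. In 1997, Heinonen and Semmes~\cite[Question 31]{HS} asked whether every oriented, closed topological manifold of dimension $n\geq4$ admits a branched covering onto $S^n$; see also the recent survey~\cite{DPT}.

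In dimension four, Piergallini and Zuddas~\cite{PZ} gave a positive answer. They use the fact that a four-manifold becomes smoothable after a point is removed, and they compactify a four-fold piecewise linear (PL) branched covering of $\R^4$. In higher dimensions, Alexander's argument applies to every manifold which is homeomorphic to a simplicial complex. However, by the work of Galewski and Stern~\cite{GS}, Matumoto~\cite{Mat} and Manolescu~\cite{Man}, there are oriented, closed manifolds without any triangulation in each dimension $n\geq6$; cf.~\cite{Man2}. Moreover, the Kirby--Siebenmann obstruction to a PL structure is dual to a cycle of dimension $n-4$, so for $n\geq5$ it survives the removal of a point.

The purpose of this paper is to settle the question in all the remaining dimensions. Our main result is the following:

\begin{thm}\label{t:main}
For each $n\geq5$ there is an integer $d(n)$ with the following property. If $M$ is a connected, oriented, closed topological $n$-manifold and $d\geq d(n)$, then there is a $d$-fold branched covering
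\[
f\colon M\longrightarrow S^n.
\]
Moreover, there is a closed set $Z\subset M$ of dimension at most $n-3$ such that $f$ is piecewise linear with respect to some PL structure on $M\setminus Z$.
\end{thm}

Manifolds of dimension at most three are triangulable. Together with~\cite{Al} and~\cite{PZ}, Theorem~\ref{t:main} therefore gives a complete answer to the question of Heinonen and Semmes:

\begin{cor}\label{c:main}
Every oriented, closed topological manifold of dimension $n\geq1$ is a branched covering of $S^n$.
\end{cor}

The set $Z$ carries the obstructions to triangulating $M$. On its complement we approximate a map of degree $d$ by a PL map. In general, infinitely many simplices are then mapped with the wrong orientation. Alexander's remedy would be to send each of them to the complement of its image, but this adds one sheet per simplex. Instead, we cancel the wrongly oriented simplices against pieces of nearby sheets, in the spirit of Hopf~\cite{Ho}. Such sheets are available because we first make the map wind many times around $Z$. Each cancellation attaches a handle to $M$, and these handles must be removed without changing the degree.

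For this last step we use an idea from the work of Neofytidis~\cite{Ne} on simply connected manifolds. The pillowcase map $T^2\longrightarrow S^2$ takes an annulus onto a disc with two branch points. In~\cite{Ne}, this is used to find $n$-balls which are doubly covered by $S^1\times D^{n-1}$, or more generally by $S^k\times D^{n-k}$, and branched coverings are cut and pasted along such balls. Here we exchange the pieces for $k=1$ and $k=n-2$. This performs surgery on a circle in the domain and leaves the target unchanged; the three-dimensional version is the Montesinos trick~\cite{Mo}. We show that all the circles which we need can be surgered in this way.

\subsection*{Outline}
In Section~\ref{s:surgery} we realize surgeries on circles by branched double coverings. In Section~\ref{s:top} we construct the set $Z$, and in Section~\ref{s:degree} we distribute the degree of a map along it. Theorem~\ref{t:main} is proved in Section~\ref{s:construction}. Section~\ref{s:final} contains some final remarks.

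\section{Surgery by branched double coverings}\label{s:surgery}

In this section we work in the PL category, for which we refer to~\cite{RS,Hu}, and we assume that $n\geq5$.

A PL map between oriented $n$-manifolds will be called \emph{positive} if it is an orientation preserving embedding on each $n$-simplex of some triangulation. Such a map is open, has discrete fibers and is a local homeomorphism off the $(n-2)$-skeleton. Along an open $(n-2)$-simplex it is topologically equivalent to $(z,v)\mapsto(z^k,v)$ for some $k\geq1$. We call it \emph{simple} if always $k\leq2$, and the images of any two $(n-2)$-simplices with $k=2$ meet in dimension at most $n-3$. A proper, simple, positive map between connected manifolds is a finite branched covering, and the meridians of its branch locus act as transpositions.

We first recall the generalized pillowcase maps of~\cite[Section 2]{Ne}. Let $\rho$ denote the reflection in the last coordinate of a sphere or a disc. The quotient of $S^k\times D^1$ by $\rho\times\rho$ is obtained from $S^k\times[0,1]$ by folding $S^k\times\{0\}$ onto a disc, so it is a $(k+1)$-ball. Taking products with discs, we obtain branched double coverings
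\[
P_1\colon S^1\times D^{n-1}\longrightarrow D^n
\qquad\text{and}\qquad
P_2\colon D^2\times S^{n-2}\longrightarrow D^n,
\]
both given as quotient maps for $\rho\times\rho$. The two involutions agree on the common boundary $S^1\times S^{n-2}$. Since homeomorphisms of $\partial D^n$ extend over $D^n$, we may assume that $P_1$ and $P_2$ agree there as well. The map $P_1$ is the product of $\id_{D^{n-2}}$ with the double covering of a disc by an annulus.

Let $h\colon N\longrightarrow V$ be a positive map. An embedded circle $c\subset N$ is a \emph{pillowcase circle} if it has arbitrarily small regular neighborhoods $T\cong S^1\times D^{n-1}$ on which $h$ is $P_1$ followed by an embedding. Replacing $P_1$ by $P_2$ gives the following:

\begin{lem}\label{l:surgery}
In this situation, the restriction of $h$ to $N\setminus\Int T$ extends to a positive map
\[
(N\setminus\Int T)\cup(D^2\times S^{n-2})\longrightarrow V,
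\]
which takes $D^2\times S^{n-2}$ onto $h(T)$ as a branched double covering.
\end{lem}

The next result provides enough pillowcase circles. Its proof is a manipulation of transpositions, of a kind familiar from the study of simple coverings in low dimensions; cf.~\cite{BE2,GK}.

\begin{prop}\label{p:circles}
Let $h\colon N\longrightarrow V$ be a proper, simple, positive map of degree at least three between connected $n$-manifolds without boundary. If $V$ is simply connected, then every loop in $N$ is freely homotopic to a pillowcase circle. This circle can be chosen disjoint from any given countable union of PL circles.
\end{prop}

\begin{proof}
Let $B\subset V$ be the branch locus and fix $v\in V\setminus B$. Let $\widetilde N$ be the universal covering of $N$, with deck group $\Pi$, and let $S\subset\widetilde N$ be the fiber over $v$. Then $\Pi$ acts freely on $S$ with at least three orbits. The monodromy action of $\pi_1(V\setminus B,v)$ on $S$ commutes with $\Pi$. It is transitive, because the preimage of $B$ does not disconnect $\widetilde N$.

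We say that distinct $s,s'\in S$ are \emph{adjacent} if there is a path from $v$ to a generic point of $B$, otherwise disjoint from $B$, whose lifts starting at $s$ and $s'$ have the same endpoint. In this case $s$ and $s'$ lie in different $\Pi$-orbits. The corresponding meridian exchanges $gs$ with $gs'$ for every $g\in\Pi$ and fixes all other points of $S$. Adjacency is invariant under the monodromy. Since $V$ is simply connected, the meridians generate $\pi_1(V\setminus B,v)$, and so the adjacency graph is connected. We note the following rule:
\begin{itemize}
\item[($*$)] if $s$ and $s''$ lie in different orbits and are both adjacent to $s'$, then they are adjacent.
\end{itemize}
Indeed, the meridian which exchanges $s'$ and $s''$ fixes $s$.

We claim that any two points in different orbits are adjacent. By ($*$) and connectedness, each point is adjacent to some point in each of the other orbits. Let $s_0,s_1,\ldots,s_l$ be a shortest path between two points in different orbits, and suppose that $l>1$. By ($*$), this path alternates between two orbits. Choose $u$ in a third orbit, adjacent to $s_0$. Applying ($*$) repeatedly, we see that $u$ is adjacent to $s_1,\ldots,s_l$. Hence $s_0$ is adjacent to $s_l$, a contradiction. This proves the claim.

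Now let $g\in\Pi$, and choose $s,s'$ in different orbits. Take paths $\beta$ and $\beta'$ exhibiting the adjacency of $s$ to $s'$ and to $gs'$ respectively. By general position, we can perturb $\beta^{-1}\beta'$ to an embedded PL arc $\gamma$ which meets $B$ exactly in two generic endpoints, and which misses the images of the given circles. Two lifts of $\gamma$ to $N$ form an embedded circle $c$. This circle lifts to a path from $s'$ to $gs'$, so it represents the conjugacy class of $g$. A small regular neighborhood of $\gamma$ is a copy of $D^2\times D^{n-2}$ which meets $B$ in $\{\text{two points}\}\times D^{n-2}$. The component of its preimage containing $c$ is the double covering branched along these two discs, which is $P_1$.
\end{proof}

\section{Topological manifolds away from codimension three}\label{s:top}

From now on, $M$ is a connected, oriented, closed topological manifold of dimension $n\geq5$, with a fixed metric inducing its topology and a base point $z_0$. A \emph{chart} is an open subset of $M$, possibly disconnected, together with an embedding in $\R^n$. We will use freely that a closed subset of dimension at most $n-2$ does not disconnect a connected $n$-manifold, and that a countable union of compact sets of dimension at most $k$ has dimension at most $k$; cf.~\cite{HW}.

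We need the following classical results.

\begin{thm}[Kirby--Siebenmann {\cite[Essays IV and V]{KS}}]\label{t:KS}
The homotopy fiber $\mathrm{TOP}/\mathrm{O}$ of $B\mathrm{SO}\longrightarrow B\mathrm{STOP}$ is $2$-connected. If $X$ is an oriented topological manifold without boundary of dimension at least five, then every lift to $B\mathrm{SO}$ of its stable tangent microbundle is the stable tangent bundle of a smooth structure on $X$.
\end{thm}

\begin{thm}[Hirsch~\cite{Hi}, Phillips~\cite{Ph}; see also~\cite{Gr}]\label{t:imm}
\leavevmode
\begin{enumerate}
\item Let $X$ and $K$ be smooth $n$-manifolds without boundary, with $X$ connected and non-compact. If $TX$ is a pullback of $TK$, then $X$ immerses in $K$.
\item Let $P$ be a parallelizable smooth manifold of dimension less than $n$. For all continuous maps $F\colon P\longrightarrow\R^n$ and $\delta\colon P\longrightarrow(0,\infty)$ there is an immersion $\iota\colon P\longrightarrow\R^n$ with $|\iota-F|<\delta$.
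\end{enumerate}
\end{thm}

Let $K=S^{n-2}\widetilde\times S^2$ be the non-trivial linear $S^{n-2}$-bundle over $S^2$. It is simply connected and not spin.

\begin{prop}\label{p:strata}
Put $L=n(n-2)$. There are closed sets $\{z_0\}=Z_0\subset Z_1\subset\cdots\subset Z_L$ in $M$ such that
\begin{enumerate}
\item each $Z_l\setminus Z_{l-1}$ is a (possibly empty) smooth submanifold of a chart, of dimension at most $n-3$, whose components are open simplices;
\item there is a local homeomorphism $M\setminus Z_L\longrightarrow K$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem~\ref{t:KS}, the space $B\mathrm{STOP}$ is simply connected, and its second homotopy group is $\Z_2$, detected by $w_2$. Hence the map $K\longrightarrow B\mathrm{STOP}$ which classifies $TK$ has simply connected homotopy fiber. We turn this map into a fibration. A \emph{$K$-structure} on a subset of $M$ is a lift, over that subset, of the classifying map of the stable tangent microbundle of $M$. Every chart has a $K$-structure. Any two $K$-structures on a subset with the homotopy type of a graph are homotopic.

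Since $\dim M=n$, a finite atlas has a finite open refinement which is the union of $n+1$ families of pairwise disjoint sets. Thus $M$ is covered by $n+1$ charts $U_0,\ldots,U_n$. Choose compact sets $C_j\subset U_j$ which still cover $M$, and compact $n$-dimensional submanifolds $B_j\subset U_j$, PL in the coordinates of $U_j$, with $C_j\subset\Int B_j$.

We construct by induction a closed set $Y_j\subset M$, an open neighborhood $W_j$ of $C_0\cup\cdots\cup C_j$ and a $K$-structure on $W_j\setminus Y_j$. We start with $Y_0=\{z_0\}$ and $W_0=U_0$. For $j\geq1$, choose a compact $(n-1)$-dimensional PL submanifold $S\subset\partial B_j\cap W_{j-1}$ whose interior contains $\partial B_j\cap(C_0\cup\cdots\cup C_{j-1})$. The open subset $S\setminus Y_{j-1}$ of $S$ has a locally finite triangulation by linear simplices. Let $Y_j$ be the union of $Y_{j-1}$ with the $(n-3)$-skeleton of this triangulation. Then $Y_j$ is closed, and
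\[
\Sigma=\Int S\setminus Y_j
\]
has the homotopy type of the dual graph of the triangulation. Put
\[
W'=W_{j-1}\setminus(\partial B_j\setminus\Int S),\qquad W_j=W'\cup\Int B_j.
\]
The hypersurface $\Sigma$ cuts $W_j\setminus Y_j$ into two parts. The part outside $\Int B_j$ has a $K$-structure by induction, and the part in $B_j$ has one coming from $U_j$. They are homotopic over $\Sigma$, so they fit together after a homotopy on a collar. This completes the induction, and $W_n=M$.

For each $j=1,\ldots,n$ we pass from $Y_{j-1}$ to $Y_j$ in $n-2$ steps, adding the open simplices of dimensions $0,\ldots,n-3$ in turn. This gives closed sets $Z_l$ satisfying (1), with $Z_L=Y_n$.

The manifold $X=M\setminus Z_L$ is connected and non-compact, and it has a $K$-structure. By Theorem~\ref{t:KS} it has a smooth structure for which $TX$ is stably isomorphic to a pullback of $TK$. Since $X$ has the homotopy type of an $(n-1)$-complex, stably isomorphic bundles of rank $n$ over $X$ are isomorphic. Now (2) follows from Theorem~\ref{t:imm}(1).
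\end{proof}

We give $M\setminus Z_L$ the PL structure pulled back from $K$. Since $K$ is compact and independent of $M$, we obtain triangulations of bounded local complexity.

\begin{lem}\label{l:triang}
There is an integer $\nu=\nu(n)$ such that, for every open cover of $X=M\setminus Z_L$, there is a triangulation of $X$ in which each simplex lies in a member of the cover and each vertex lies in at most $\nu$ simplices.
\end{lem}

\begin{proof}
We use a Whitney decomposition. Fix a subdivision of $K$ into a cube complex, identify each cube with a Euclidean unit cube, and pull back the length metric to $X$. A dyadic cube in $X$ is a subset which is mapped homeomorphically onto a dyadic subcube of an $n$-cube of $K$. We write $|Q|$ for the Euclidean diameter of such a cube $Q$.

Choose a $1$-Lipschitz function $r\colon X\longrightarrow(0,1]$ such that the ball of radius $r(x)$ about $x$ lies in a member of the cover and is mapped homeomorphically onto the corresponding ball of $K$. Consider the dyadic cubes which are maximal subject to $|Q|\leq\frac1{10}\min_Q r$. They cover $X$ and have disjoint interiors. By maximality,
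\[
r(x)/22\leq|Q|\leq r(x)/10\qquad\text{for all }x\in Q.
\]
So these cubes form a locally finite family, and the sizes of two which meet differ by a factor of at most two. Hence each meets a number of others which is bounded in terms of $K$. We triangulate the faces of these cubes in order of increasing dimension, by coning from the center each face which is not a union of smaller faces. The number of simplices in each cube is again bounded in terms of $K$.
\end{proof}

\section{Distribution of the degree}\label{s:degree}

In this section we construct a map $M\longrightarrow S^n=\R^n\cup\{\infty\}$ whose fibers are divided into clusters. Each cluster will have large degree, and the clusters will become small near $Z_L$.

Let $Z$ be a non-empty closed subset of a compact metric space, and let $X$ be its complement. A family of subsets of $X$ is \emph{fine} if it is locally finite in $X$ and, for each $\varepsilon>0$, only finitely many of its members have diameter greater than $\varepsilon$. Given two fine families of compact sets, we may enlarge each member of the first by all the members of the second which meet it. The result is again a fine family of compact sets.

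Suppose now that $z_0\in Z\subset M$, and that $F\colon M\longrightarrow S^n$ is continuous with $F^{-1}(\infty)=\{z_0\}$. For $m\geq1$, an \emph{$m$-system} for $(F,Z)$ consists of a space $E$, not necessarily Hausdorff, and a factorization of $F|_X$ as
\[
X=M\setminus Z\stackrel{G}\longrightarrow E\stackrel{\pi}\longrightarrow\R^n,
\]
where $G$ is continuous, $\pi$ is a local homeomorphism, and the following conditions hold.
\begin{itemize}
\item[(S1)] There are an open cover $\{O_i\}$ of $E$ and a fine family $\{A_i\}$ of compact subsets of $X$ such that $G^{-1}(O_i)\subset A_i$.
\item[(S2)] For each $e\in E$, the local degree of $F$ along $G^{-1}(e)$ is at least $m$.
\end{itemize}
We call $G^{-1}(e)$ a \emph{cluster}. It is open and closed in $X\cap F^{-1}(\pi(e))$, because $\pi$ has discrete fibers, and it is compact by (S1). Thus the local degree in (S2) is defined. Note that (S2) forces $G$ to be surjective.

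Systems are stable under small perturbations:

\begin{lem}\label{l:stable}
Given an $m$-system for $(F,Z)$, there are a continuous function $\delta\colon X\longrightarrow(0,\infty)$, a fine family $\{A_i^*\}$ of compact sets and, for each $x\in X$, a continuous section $s_x$ of $\pi$ over the open ball of radius $\delta(x)$ about $F(x)$, with the following properties.
\begin{enumerate}
\item Each point of $X$ has a neighborhood $U$ such that the $s_x$, $x\in U$, are restrictions of a single continuous section.
\item If $s_x$ takes a value in $O_i$, then $x\in A_i^*$.
\item Let $F'\colon X\longrightarrow\R^n$ be continuous with $|F'-F|<\delta$, and extend it by $F$ on $Z$. Then $F'$ is continuous and homotopic to $F$, and $G'(x)=s_x(F'(x))$ defines an $m$-system for $(F',Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a locally finite family of compact sets $C_a\subset X$ whose interiors cover $X$, and open sets $W_a\supset G(C_a)$, such that $\pi$ is injective on $W_a$ and each $W_a$ lies in some $O_j$. The sections $(\pi|_{W_a})^{-1}$ and $(\pi|_{W_b})^{-1}$ agree on $\pi(W_a\cap W_b)$, which is an open neighborhood of the compact set $F(C_a\cap C_b)$. Choose $\delta\leq\dist(\cdot,Z)$ so small that this neighborhood contains the $\delta(x)$-ball about $F(x)$ whenever $x\in C_a\cap C_b$. For $x\in C_a$, let $s_x$ be the restriction of $(\pi|_{W_a})^{-1}$. This is independent of $a$, and (1) holds.

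Let $A_i^*$ be the union of all $A_j$ which meet $A_i$. Suppose that $x\in C_a$, that $W_a\subset O_j$ and that $s_x$ takes a value in $O_i$. Then $x\in A_j$ and $O_i\cap O_j\neq\emptyset$. Since $G$ is surjective, $A_j$ meets $A_i$. This proves (2).

For (3), the straight-line homotopy $F_t$ from $F$ to $F'$ extends continuously over $Z$, because $\delta\leq\dist(\cdot,Z)$. By (1), it has the continuous lift $G_t(x)=s_x(F_t(x))$, with $G_0=G$. Condition (S1) for $G'=G_1$ follows from (2). Also by (2), the set $\{(x,t):G_t(x)=e\}$ is compact, and it is open in $\{(x,t):F_t(x)=\pi(e)\}$. So (S2) follows from the homotopy invariance of the degree.
\end{proof}

We now enlarge $Z$ by one stratum. The map is made to wind around the new stratum, and the resulting sheets are split off as new clusters.

\begin{lem}\label{l:step}
Let $P\subset X$ be closed in $X$, and suppose that it is a smooth submanifold of a chart, of codimension $q\geq3$, whose components are open simplices. If $(F,Z)$ has an $(n+1)m$-system, then $F$ is homotopic to a map $F'$ such that $F'|_Z=F|_Z$, the restriction $F'|_P$ is a smooth immersion, and $(F',Z\cup P)$ has an $m$-system.
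\end{lem}

\begin{proof}
We use the notation of Lemma~\ref{l:stable}. By Theorem~\ref{t:imm}(2), there is an immersion $\iota\colon P\longrightarrow\R^n$ with $|\iota-F|<\delta$. We may take it to be self-transverse, so that each of its fibers has at most $n$ points. The components of $P$ are contractible, so the normal bundles of $P$ and of $\iota$ are trivial. Therefore $\iota$ extends to an orientation preserving local homeomorphism $\varphi$ from an open neighborhood of $P$ to $\R^n$, with $|\varphi-F|<\delta$. Its lift $\widetilde\varphi(x)=s_x(\varphi(x))$ is a local homeomorphism to $E$.

We claim that $\widetilde\varphi$ is at most $n$-to-one on a smaller neighborhood of $P$. Let $T$ be a neighborhood of $P$ which is closed in $X$ and lies in the domain of $\varphi$. Let $Q_i$ be the set of $(n+1)$-tuples of distinct points of $T\cap A_i^*$ with a common image under $\varphi$. Since $\varphi$ is locally injective, $Q_i$ is compact. None of its tuples lies entirely in $P$. Hence there is $\varepsilon_i>0$ such that each tuple in $Q_i$ has an entry at distance at least $\varepsilon_i$ from $P$. By local finiteness, $P$ has a neighborhood $T'\subset T$ such that $\dist(\cdot,P)<\varepsilon_i$ on $T'\cap A_i^*$ for all $i$. By Lemma~\ref{l:stable}(2), any $n+1$ distinct points of $T'$ with a common image under $\widetilde\varphi$ would form a tuple in some $Q_i$. This is impossible, and the claim follows.

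Choose a tubular neighborhood $P\times\R^q\subset T'$, and write $D(t)$ for the closed disc of radius $t$ in $\R^q=\mathbb{C}\times\R^{q-2}$. Consider the winding map
\[
w\colon P\times\R^q\longrightarrow P\times\R^q,\qquad
w(p,re^{i\theta},u)=(p,re^{im\theta},u).
\]
It preserves the norm on $\R^q$, and each of its fibers is a finite set of total local degree $m$. We take the tubular neighborhood so thin that
\begin{itemize}
\item $P\times D(3)$ is closed in $X$, and $|\varphi\circ w-F|<\delta$ on it;
\item each $\{p\}\times D(3)$ has diameter at most $\dist(p,Z)$ and lies in a set $U$ as in Lemma~\ref{l:stable}(1).
\end{itemize}
Let $F'$ be $\varphi\circ w$ on $P\times D(2)$, let it be $F$ outside $P\times D(3)$, and interpolate linearly in between. Lemma~\ref{l:stable} gives an $(n+1)m$-system $G'\colon X\longrightarrow E$ for $(F',Z)$, and $G'=\widetilde\varphi\circ w$ on $P\times D(2)$.

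Put $\Omega=P\times\{0<|v|<2\}$. Let $E''$ be the quotient of $E\sqcup\Omega$ in which each $(p,v)\in\Omega$ with $|v|>1$ is identified with $\widetilde\varphi(p,v)$. The quotient map is open, because we glue along an open set by a local homeomorphism. It follows that $\pi$ and $\varphi$ induce a local homeomorphism $E''\longrightarrow\R^n$. As a set,
\[
E''=E\sqcup(P\times\{0<|v|\leq1\}).
\]
Define $G''\colon X\setminus P\longrightarrow E''$ by $w$ on $\Omega$ and by $G'$ on $X\setminus(P\times D(1))$. The two definitions agree on the overlap of these open sets, so $G''$ is a continuous lift of $F'$.

We verify (S2). The cluster over a point of $P\times\{0<|v|\leq1\}$ is a fiber of $w$, and so it has degree $m$. The cluster over $e\in E$ is obtained from $G'^{-1}(e)$ by deleting its intersection with $P\times D(1)$. By the claim, this intersection consists of at most $n$ fibers of $w$. The remaining degree is therefore at least $(n+1)m-nm=m$.

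For (S1), we first take the images in $E''$ of the open sets
\[
O_i\sqcup\{(p,v)\in\Omega:|v|>1/2,\ \widetilde\varphi(p,v)\in O_i\}.
\]
Their preimages lie in the compact sets $A_i^*\setminus(P\times\Int D(1/2))$, which form a fine family in $X\setminus P$. The rest of $E''$ is covered by the $w$-invariant open sets
\[
C\times\{2^{-k-1}<|v|<2^{-k+1}\},\qquad k\geq1,
\]
where, for each $k$, the set $C$ runs through a fine cover of $P$ by relatively compact open subsets of $P$ of diameter less than $1/k$. The diameter of $\{p\}\times D(2^{-k+1})$ tends to zero as $p$ leaves the compact subsets of $P$, and it tends to zero uniformly in $p$ as $k\to\infty$. Hence the closures of these sets also form a fine family of compact subsets of $X\setminus P$.
\end{proof}

From now on we write $Z=Z_L$ and $X=M\setminus Z$.

\begin{prop}\label{p:system}
Let $m\geq1$ and $d\geq(n+1)^Lm$. Then there is a map $F\colon M\longrightarrow S^n$ of degree $d$, with $F^{-1}(\infty)=\{z_0\}$, such that
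\begin{enumerate}
\item $(F,Z)$ has an $m$-system;
\item $F|_Z$ has countable fibers and $\dim F(Z)\leq n-3$;
\item if $V$ is an open round ball in $S^n$, or $S^n$ itself, then $V\setminus F(Z)$ is connected and simply connected.
\end{enumerate}
\end{prop}

\begin{proof}
Map a closed coordinate ball about $z_0$ onto a ball about $\infty$ by a winding map of degree $d$, and extend over the rest of $M$ with values in $\R^n$. This map has a $d$-system with respect to $Z_0$, given by $E=\R^n$ and $O_i=\{i-1<|y|<i+1\}$, $i\geq0$. We apply Lemma~\ref{l:step} successively to the $L$ strata of Proposition~\ref{p:strata} and obtain (1).

The resulting map is a smooth immersion on each stratum, and the strata have dimension at most $n-3$. This gives (2). It also gives (3), because generic smooth arcs and discs miss $\infty$ and the images of these immersions.
\end{proof}

\section{Construction of the branched coverings}\label{s:construction}

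We now prove Theorem~\ref{t:main}. With $\nu$ as in Lemma~\ref{l:triang}, we set
\[
b=n(n+1)\nu,\qquad m=2b+n2^n+3^n,\qquad d(n)=(n+1)^{n(n-2)}m.
\]
Fix $d\geq d(n)$, and take $F$ from Proposition~\ref{p:system}.

By Lemmas~\ref{l:triang} and~\ref{l:stable}, we may assume that $F|_X$ is linear on each simplex of a triangulation of $X$, whose simplices form a fine family and in which each vertex lies in at most $\nu$ simplices. This perturbation does not change $F|_Z$, and we still have an $m$-system $G\colon X\longrightarrow E$. We choose the images of the vertices in general position. Then $F$ embeds each $n$-simplex, and we call the simplex positive or negative according to the effect on orientations. Moreover, the images of $n+1$ pairwise disjoint $(n-1)$-simplices have no common point. It follows that
\begin{equation}\label{eq:b}
\text{for each $y\in\R^n$, at most $b$ of the $n$-simplices $\Delta$ satisfy $y\in F(\partial\Delta)$.}
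\end{equation}
Indeed, a maximal pairwise disjoint family of such simplices has at most $n$ members, and every such simplex contains one of their vertices.

The first step is to match the negative part of $X$ with pieces of the positive part. There is no bound on the number of negative simplices over a point. It is therefore essential that the losses in the following count are additive.

\begin{lem}\label{l:packing}
Each negative simplex can be cut into finitely many convex $n$-cells $D_\alpha$, and for each of these cells one can choose a cell $D'_\alpha$ in the interior of a positive simplex, such that
\begin{enumerate}
\item $F(D'_\alpha)=F(D_\alpha)$, and all the cells $D'_\alpha$ are pairwise disjoint;
\item the sets $D_\alpha\cup D'_\alpha$ form a fine family;
\item each negative simplex $\Delta$ has an interior point $x_\Delta$ at which $2^n$ cells meet, with images forming the coordinate orthants near $F(x_\Delta)$.
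\end{enumerate}
\end{lem}

\begin{proof}
We enumerate the negative simplices and treat them one at a time. For each of them, we cut its image by a cubical grid parallel to the coordinate axes, and we keep the pieces of dimension $n$. No hyperplane will belong to two of these grids. We will also arrange that corresponding points of $D_\alpha$ and $D'_\alpha$ lie in the same cluster.

Suppose that the simplices preceding $\Delta$ have been treated. A point is \emph{free} if it lies in the interior of a positive simplex and in none of the finitely many cells $D'_\alpha$ chosen so far. We claim that every cluster $C$ has at least $3^n$ free points.

Let $F(C)=\{y\}$, and let $p$ and $q$ be the numbers of points of $C$ in the interiors of positive and of negative simplices respectively. The local degree at a point is at most the number of $n$-simplices containing it, and each simplex contains at most one point of $C$. By \eqref{eq:b}, the remaining points of $C$ therefore contribute at most $b$ to its degree. Thus
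\[
p-q\geq m-b.
\]
At most $q+b$ negative simplices meet $C$. Each of those already treated has exactly one cell meeting $C$, unless $y$ lies on a hyperplane of its grid, in which case it has at most $2^n$. The point $y$ lies on hyperplanes of at most $n$ grids, one for each coordinate direction. So at most $q+b+n2^n$ of the earlier cells $D_\alpha$ meet $C$. A cell $D'_\alpha$ meets $C$ only if $D_\alpha$ does, and then in a single point. Hence the number of free points of $C$ is at least
\[
p-(q+b+n2^n)\geq m-2b-n2^n=3^n,
\]
as claimed.

Let $x\in\Delta$, and choose $3^n$ free points in its cluster. They lie in different positive simplices and determine local inverses $t_1,\ldots,t_{3^n}$ of $F$ on a neighborhood $U_x$ of $F(x)$. If $U_x$ is small, then all values of the $t_j$ are free. Since $\pi$ is a local homeomorphism, we may also assume that
\[
G\circ t_j=G\circ(F|_\Delta)^{-1}\qquad\text{on }U_x\cap F(\Delta).
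\]
Choose a grid so fine that each piece of the compact set $F(\Delta)$ lies in some $U_x$, and that some vertex of the grid is interior to $F(\Delta)$. After a generic translation, it shares no hyperplane with the earlier grids.

Each piece now has $3^n$ admissible lifts, lying in different positive simplices, and it meets at most $3^n-1$ other pieces. We can therefore choose lifts one after the other, so that pieces which meet are lifted to different simplices. These lifts are pairwise disjoint and miss all the earlier ones. This completes the induction and proves (1) and (3).

Finally, if $D_\alpha\subset\Delta$, then $D_\alpha\cup D'_\alpha$ lies in the union of the sets $A_i$ of (S1) which meet $\Delta$. This proves (2).
\end{proof}

Next, we cancel each $D_\alpha$ against $D'_\alpha$. Choose a convex $n$-cell $D^-_\alpha\subset\Int D_\alpha$. Enlarge $D'_\alpha$ to a convex neighborhood $D^+_\alpha$, an $n$-cell in the interior of the same positive simplex. We take these neighborhoods so small that they are pairwise disjoint and the sets $D_\alpha\cup D_\alpha^+$ still form a fine family. Put
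\[
M^\circ=M\setminus\bigcup_\alpha(\Int D^-_\alpha\cup\Int D^+_\alpha).
\]
On each shell $D_\alpha\setminus\Int D^-_\alpha$ we replace $F$ by a PL homeomorphism
\begin{equation}\label{eq:shell}
D_\alpha\setminus\Int D^-_\alpha\longrightarrow F(D^+_\alpha)\setminus\Int F(D_\alpha)
\end{equation}
which agrees with $F$ on $\partial D_\alpha$. The shell is now sent to the opposite side of $F(\partial D_\alpha)$, so \eqref{eq:shell} preserves the orientation. Both $\partial D^-_\alpha$ and $\partial D^+_\alpha$ are mapped homeomorphically onto $\partial F(D^+_\alpha)$. We glue them to a single sphere $S_\alpha$ by identifying points with the same image.

Let $M'$ be the resulting quotient of $M^\circ$. By fineness, the gluing relation is closed, so $M'$ is a compact metrizable space containing $Z$. For the same reason, the induced map
\[
h\colon M'\longrightarrow S^n
\]
is continuous. It agrees with $F$ on $Z$. The complement $X'=M'\setminus Z$ is an oriented PL manifold, obtained from $X$ by adding one handle $S^{n-1}\times[0,1]$ for each $\alpha$, and $h|_{X'}$ is positive.

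We say that a statement holds for \emph{generic} $y\in S^n$ if it holds outside the union of $F(Z)$ with countably many affine hyperplanes. A generic fiber of $F$ is finite, and its signed cardinality is $d$. In passing to $h$, we have deleted each of its negative points together with one positive point. A point in $D^+_\alpha\setminus D'_\alpha$ has merely been replaced by a point of the shell. Hence a generic fiber of $h$ has exactly $d$ points. We also note that the local degree of $h$ at $x_\Delta$ is $2^n-1$, because each of the $2^n$ shells meeting there covers the complement of one orthant.

\begin{lem}\label{l:simple}
We may assume that $h|_{X'}$ is simple, without changing $h|_Z$, the cardinality of a generic fiber, or the local degrees at the points $x_\Delta$.
\end{lem}

\begin{proof}
Triangulate $X'$ by a fine family of simplices on which $h$ is linear, with the $x_\Delta$ among the vertices. Let $\sigma$ be an $(n-2)$-simplex of local degree $k\geq2$. A small convex polygon $C$, transverse to $h(\sigma)$ at the barycenter, lifts to a disc $\widetilde C$ in the star of $\sigma$. On the join $\partial\sigma*\widetilde C$, the map $h$ is the join of $h|_{\partial\sigma}$ with a $k$-fold branched covering $\widetilde C\longrightarrow C$. If the polygons are small, then the joins for different $\sigma$ meet only in the $(n-3)$-skeleton.

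Replace $\widetilde C\longrightarrow C$, relative to the boundary, by a $k$-fold PL branched covering with $k-1$ simple branch points, and take the join again. We choose the polygons and the branch points successively in general position, so that the images of the new branching simplices meet in dimension at most $n-3$. The new map is positive and simple. It is continuous at $Z$ by fineness, and each join still covers its image $k$ times. Finally, the join of $h|_{\partial\sigma}$ with a homotopy between the two disc maps creates no new preimages of $h(\partial\sigma)$. Hence the local degrees at the vertices are unchanged.
\end{proof}

It remains to remove the handles.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We first choose a circle through each handle. The set $X'\cap h^{-1}(F(Z))$ is closed in $X'$ and has dimension at most $n-3$, because $h$ embeds each simplex. So neither this set nor $Z$ separates locally. Since $M$ is compact and locally connected, and the sets $D^-_\alpha\cup D^+_\alpha$ form a fine family, we can join two identified points of $\partial D^-_\alpha$ and $\partial D^+_\alpha$ by a PL arc $\gamma_\alpha\subset X$, so that these arcs form a fine family. We reroute each arc around the finitely many balls $D^\pm_\beta$ which it meets; this preserves fineness. After a small perturbation, the arcs are pairwise disjoint, meet the balls only at their endpoints, and miss $h^{-1}(F(Z))$. Each $\gamma_\alpha$ becomes a circle $c_\alpha\subset X'$ which crosses $S_\alpha$ transversally in one point.

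Choose a fine family of pairwise disjoint regular neighborhoods $H_\alpha\subset X$ of the sets $D^-_\alpha\cup\gamma_\alpha\cup D^+_\alpha$. These are $n$-balls. The image $H'_\alpha\subset X'$ of $H_\alpha\cap M^\circ$ is a ball with one handle, and
\begin{equation}\label{eq:outside}
M\setminus\bigcup_\alpha\Int H_\alpha=M'\setminus\bigcup_\alpha\Int H'_\alpha.
\end{equation}
By the handle cancellation lemma~\cite[Chapter 6]{RS}, surgery on $c_\alpha$, with any framing, turns $H'_\alpha$ into a ball.

We now show that the $c_\alpha$ can be made into pillowcase circles. The fibers of $h$ are countable, by Proposition~\ref{p:system}(2). Since $M'$ is compact, it follows that
\begin{equation}\label{eq:light}
\text{connected subsets of $M'$ with sufficiently small image have small diameter.}
\end{equation}
Otherwise, a Hausdorff limit of their closures would be a non-trivial continuum in a fiber.

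Let $\Delta$ be the negative simplex containing $D_\alpha$, and let $R_\alpha\subset X'$ be the union of $c_\alpha$ with the image of $\Delta\cap M^\circ$. This is a compact, connected set containing $x_\Delta$, and the $R_\alpha$ form a fine family. Choose $V_\alpha\supset h(R_\alpha)$ to be an open round ball, or $S^n$ itself, so that the diameters of the $V_\alpha$ tend to zero. Let $\widehat N_\alpha$ be the component of $X'\cap h^{-1}(V_\alpha)$ containing $R_\alpha$. By \eqref{eq:light}, the diameters of the $\widehat N_\alpha$ tend to zero. They approach $Z$, as the $R_\alpha$ do, so they form a fine family. The set
\[
N_\alpha=\widehat N_\alpha\setminus h^{-1}(F(Z))
\]
is connected and contains $c_\alpha$. It is thus a component of $h^{-1}(V_\alpha\setminus F(Z))$. Since $M'$ is compact, the restriction
\[
h\colon N_\alpha\longrightarrow V_\alpha\setminus F(Z)
\]
is proper. It is simple and positive, and its degree is at least $2^n-1$, because $\widehat N_\alpha$ is a neighborhood of $x_\Delta$. Its target is simply connected by Proposition~\ref{p:system}(3). Therefore Proposition~\ref{p:circles} gives a pillowcase circle $c'_\alpha$ which is homotopic to $c_\alpha$ in $N_\alpha$. We choose these circles successively, disjoint from one another and from all the $c_\beta$.

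The homotopies form a fine family of singular annuli in $X'$. Since $n\geq5$, general position makes them embedded and pairwise disjoint, keeping the boundaries fixed and the family fine. We push each $c_\alpha$ across its annulus by a PL ambient isotopy supported in a thin neighborhood of that annulus. If these neighborhoods are chosen to be pairwise disjoint and fine, then we obtain an orientation preserving PL homeomorphism $\psi$ of $X'$ with $\psi(c_\alpha)=c'_\alpha$ for all $\alpha$, and $\psi$ extends continuously by the identity on $Z$. After replacing $h$ by $h\circ\psi$, every $c_\alpha$ is a pillowcase circle.

We apply Lemma~\ref{l:surgery} to a neighborhood of $c_\alpha$ in $\Int H'_\alpha$, for each $\alpha$. This turns $H'_\alpha$ into a ball, which we identify with $H_\alpha$ by a PL homeomorphism extending the identity on the boundary. Using $h$ on the set \eqref{eq:outside}, we obtain a map
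\[
f\colon M\longrightarrow S^n.
\]
It is continuous, because $f(H_\alpha)=h(H'_\alpha)$ and the families $\{H_\alpha\}$ and $\{H'_\alpha\}$ are fine. It agrees with $F$ on $Z$, it is a positive PL map on $X$, and its generic fibers have exactly $d$ points, each of local degree one.

Finally, we check that $f$ is a branched covering. Its fibers are compact and countable. So each $x\in M$ has arbitrarily small open neighborhoods $U$ with $f(x)\notin f(\partial U)$. For such $U$, the degree $\deg(f,U,y)$ is constant for $y$ near $f(x)$. Since $X$ is dense and $f|_X$ is open, $f(U)$ contains generic points arbitrarily close to $f(x)$. At such a point, the degree is the number of preimages in $U$, and so it is positive. Hence $f(U)$ contains a neighborhood of $f(x)$, which shows that $f$ is open. If a fiber contained $d+1$ points, then by openness every nearby fiber would contain at least $d+1$ points. This contradicts the count for generic fibers. Thus all fibers have at most $d$ points, and $f$ is a $d$-fold branched covering.
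\end{proof}

\begin{rem}
The dimension of $Z$ enters through Proposition~\ref{p:system}(3). If $F(Z)$ had codimension two, then the monodromy over $V_\alpha\setminus F(Z)$ would not have to be generated by transpositions. This is why we immerse $M\setminus Z$ in the non-spin manifold $K$: an immersion in $\R^n$ would require the removal of a cycle dual to $w_2(M)$.
\end{rem}

\section{Final remarks}\label{s:final}

\subsection{Wild branch loci}
In general, the branch locus in Theorem~\ref{t:main} cannot be made polyhedral. Suppose that the branch locus of $f\colon M\longrightarrow S^n$ lies in the $(n-2)$-skeleton of a triangulation of $S^n$. Then $f$ is the completion, in the sense of Fox~\cite{Fox}, of a finite covering of the complement of that skeleton, and the triangulation lifts to $M$; see also~\cite{LP}. So if $M$ is not triangulable, no branched covering $M\longrightarrow S^n$ has its branch locus in such a skeleton. In our construction, the failure of piecewise linearity is confined to $Z$. This set plays the role of the single exceptional point in the four-dimensional construction of~\cite{PZ}.

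\subsection{The degree}
Berstein and Edmonds~\cite{BE} showed that every branched covering $T^n\longrightarrow S^n$ has degree at least $n$. Hence any bound $d(n)$ as in Theorem~\ref{t:main} satisfies $d(n)\geq n$. The value obtained above is much larger, mainly because each application of Lemma~\ref{l:step} divides the available degree by $n+1$. In dimension four, the lower bound is attained for all topological manifolds~\cite{PZ}. We do not know whether every connected, oriented, closed, non-triangulable $n$-manifold is an $n$-fold branched covering of $S^n$ when $n\geq6$.

\end{document}
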